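\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]

\def\pa{\partial}
\newcommand{\nabb}{\mbox{$\nabla \mkern-13mu /$\,}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\bb}{\mathbf b}
\newcommand{\B}{\mathcal B}
\newcommand{\I}{\mathcal I}
\newcommand{\LL}{\mathcal L}

\begin{document}
\title{Energy currents and decay for the wave equation on black holes
without hidden symmetries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fix any subextremal Kerr metric. We prove that on an open dense set of its
small stationary perturbations, with no axisymmetry or hidden symmetry
assumed, the wave equation $\Box_g\phi=0$ has a current, quadratic in finitely
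many derivatives of $\phi$, whose energy density is nonnegative and whose
divergence is nonpositive at every point. On any prescribed compact region the
divergence degenerates only at the trapped set. Boundedness and integrated
local energy decay follow from the divergence theorem alone. We deduce this
from a criterion which involves no smallness: on a large class of analytic
stationary black holes, such a current exists if and only if mode stability
holds.
\end{abstract}

The most direct way to prove decay for solutions of
\begin{equation}\label{wave}
\Box_g\phi=0
\end{equation}
on a black hole is to exhibit a current $J$, quadratic in the derivatives of
$\phi$, whose energy density and divergence have signs. No transform and no a
priori integrability in time are then needed. On Schwarzschild, Dafermos and
Rodnianski~\cite{note} constructed a second order current whose divergence has
a sign on each sphere of symmetry. It replaced the currents of~\cite{red},
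defined one spherical harmonic at a time, and their motive was the passage to
perturbed spacetimes.

The obstacle to that passage is trapping. The divergence must degenerate on
the trapped null geodesics~\cite{sb}, and these move with the metric.
Alinhac~\cite{al} showed that first order multipliers fail already on Kerr.
Andersson and Blue~\cite{ab} recovered differential multipliers for $|a|\ll M$
by commuting with Carter's operator. The range $|a|<M$ was first treated with
frequency localised currents~\cite{drsr}. He and Klainerman~\cite{hk} have now
extended the method of~\cite{ab} to this range, using also a splitting in
azimuthal frequency, a form of Whiting's transformation and a continuity
argument. The perturbations in the proofs of nonlinear
stability~\cite{hi,ms,sz} settle down to Kerr. A perturbation which destroys
the symmetries for all time has a trapped set that is in general only finitely
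differentiable. To our knowledge such trapping has been treated only with
pseudodifferential operators~\cite{wz,dy}.

We show that differential currents exist nonetheless. \emph{Let $|a|<M$. For
Kerr, and for every $g$ in an open dense set of its small stationary
perturbations, and for every compact spatial region $K$, there is a current $J$
such that at every point and for every solution of~\eqref{wave}}
\[
J^0\ge 1_K\sum_{|\alpha|\le k}|\pa^\alpha\phi|^2,\qquad
-\dv J\ge 1_K\Big(\sum_{|\alpha|<k}|\pa^\alpha\phi|^2+\sum_i|B_i\phi|^2\Big).
\]
\emph{The $B_i$ are differential operators of order $k$ whose symbols vanish
together, on the null cone, only at the trapped set.} See
Theorem~\ref{generic}. Behind this is Theorem~\ref{criterion}, which says that
for a general class of analytic black holes the only obstruction to such a
current is a non-decaying mode.

There are two main ideas. The first is that the trapped set has the same
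dimension as space, so that generically only finitely many trapped directions
lie over each point. By Malgrange's preparation theorem it is then cut out by
polynomials in the momenta, and these take the place of Carter's constant. This
gives a current which is good up to lower order terms
(Sections~\ref{secsos} and~\ref{sechigh}). The second is that these terms can be
removed by duality. If no current removes them, the Hahn--Banach theorem
produces a formal solution of~\eqref{wave}. We show that the red-shift makes it
analytic, and hence that it is a true mode (Section~\ref{seclow}).

Several tools are borrowed. Polynomial converse Lyapunov theorems for ordinary
differential equations are in~\cite{pe,ap}, and the addition of a high power to
obtain a sum of squares is from~\cite{ln}. The separation argument is modelled
on noncommutative real algebra~\cite{sc}. Analyticity of true modes across
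horizons is proved in~\cite{pv}, our continuation argument follows
Calabi~\cite{ca}, and the escape function is built as in~\cite{gs}.

\section{Energy current templates}

Let $X=\{x\in\mathbb R^3:r=|x|>r_0\}$, and let $g$ be a Lorentzian metric on
$\mathbb R_t\times X$, smooth up to $r=r_0$. The coefficients of $g$, and of all
operators and currents below, are independent of $t$. Put
\[
T=\pa_t,\qquad p=g^{\mu\nu}\xi_\mu\xi_\nu,\qquad H=\tfrac12\{p,\cdot\},\qquad
\tau=-\xi(T),
\]
and $s=1/r$, $\omega=x/r$, $\tilde g=r^{-2}g$. We always assume the following.

\begin{itemize}
\item[(A)] $dt$ is timelike and $t$ increases to the future. Near $r=r_0$, $dr$
is timelike and $r$ decreases to the future. The metric $\tilde g$ extends
smoothly to $s=0$, and
\[
\tilde g^{-1}=2\xi_t\xi_s+s^2\xi_s^2+|\xi_\omega|^2
+\xi_t\,l(\xi_t,\xi_\omega)+s\,l'(\xi_t,s\xi_s,\xi_\omega),
\]
with $l$ linear and $l'$ quadratic, both with smooth coefficients.
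\item[(B)] (Red-shift.) There is a future timelike vector field $N$ such that
$n=-\xi(N)$ satisfies $Hn<0$ at all future null covectors with $\tau=0$.
\end{itemize}

A \emph{form} of order $k$ is an expression
$\sum_{|\alpha|,|\beta|\le k}c_{\alpha\beta}(x)\pa^\alpha\phi\,\pa^\beta\phi$
with locally bounded coefficients, where $\pa=(\pa_t,\pa_x)$. Its symbol is
$\sum_{|\alpha|=|\beta|=k}c_{\alpha\beta}\xi^{\alpha+\beta}$. We write
$|\phi|_k^2=\sum_{|\alpha|\le k}|\pa^\alpha\phi|^2$. A \emph{current} is a vector
field $J$ whose components are forms with $C^1$ coefficients, and $J^0=dt(J)$.
Relations between forms are understood pointwise, on all jets annihilated by
the operators $\pa^\alpha\Box_g$. On complex $\phi$, a real form is summed over
the real and imaginary parts. Cutoffs $\chi,\chi'$ are smooth, nonnegative and
compactly supported in $X$, and $\chi'=1$ near the support of $\chi$.

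The basic template is
\[
J^V_\mu[\phi]=-\big(\pa_\mu\phi\,\pa_\nu\phi
-\tfrac12g_{\mu\nu}\pa^\alpha\phi\,\pa_\alpha\phi\big)V^\nu .
\]
It is future causal if $V$ is future timelike. Let $S$ be a differential
operator with top order part $\sigma(x,\pa)$, and put $q=-\xi(V)\sigma^2$. On the
null cone, $J^V[S\phi]$ has symbol $q\xi^\mu$ and its divergence has symbol $Hq$.

Near infinity we use an $r$-weighted current of the type introduced
in~\cite{rp}. Set
\[
\psi=r\phi,\qquad e[\phi]=(s\psi_s)^2+\psi_t^2+|\nabb\psi|^2+\psi^2,
\]
where $\nabb$ is the gradient on the unit sphere.

\begin{proposition}\label{far}
For $R_0$ large there is a first order current $J^\infty$, vanishing for
$r\le R_0$, with $(J^\infty)^0\ge0$ and with symbol $q_\infty\xi^\mu$, $q_\infty$
linear. For $r\ge R_0+1$, $(J^\infty)^0$ is positive definite and
$-\dv J^\infty\ge cr^{-4}e$. The outward flux densities of $J^\infty$ and $J^T$
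through $\{s=\mathrm{const}\}$ are at least $-Cse$.
\end{proposition}
\begin{proof}
We have $\Box_{\tilde g}\psi=(s\Box_{\tilde g}s^{-1})\psi=O(s)\psi$. For small
$s>0$, both $T$ and $V=(1+As)\pa_t-s\pa_s$ are future timelike. With respect to
$\tilde g$,
\begin{align*}
-\dv J^V[\psi]&=\tfrac12(s\psi_s)^2+\tfrac12|\nabb\psi|^2+A\psi_t^2
+O(|\psi_t|e^{1/2})+O_A(s)e,\\
-\dv(\psi^2V)&=\psi^2-2\psi V\psi+O(s)\psi^2 .
\end{align*}
Take $A$ large, then $\epsilon$ small, then $R_0$ large. Let $J^\infty$ be
$r^{-4}(J^V[\psi]+\epsilon\psi^2V)$, cut off in $R_0\le r\le R_0+1$. Both flux
densities equal $\psi_t^2+O(s)e$.
\end{proof}

We may take $N=T$ for $r\ge R_0$. Call a current $J$ \emph{admissible} if
$J^0\ge0$, if $J=0$ near $r=r_0$, and if for large $r$ it is a finite sum of
currents $J^\infty[f(T)\phi]$ and $J^T[f(T)\phi]$ with $f$ a polynomial. For
compactly supported forms, write
\[
Q\preceq Q'\quad\text{if}\quad \dv J+Q-Q'\le0\quad\text{for some admissible }J.
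\]
This relation is transitive, additive, and preserved by $\phi\mapsto f(T)\phi$.
A spatial divergence is both $\preceq0$ and $\succeq0$. If $E\ge0$, the current
$ET$ shows that $\pa_tE\succeq0$. We abbreviate $E^+=E+\pa_tE$.

A \emph{mode} is a nonzero smooth solution $\phi=e^{\lambda t}u(x)$ with
$\re\lambda\ge0$ and $\int_{t=0,\,r>R_0}e[\phi]\,ds\,d\omega<\infty$. For a mode,
$\liminf_{s\to0}s\int e\,d\omega=0$. Hence every admissible $J$ satisfies
\begin{equation}\label{modeid}
\int_{t=0}\big(-\dv J+2\re\lambda\,J^0\big)\le0 .
\end{equation}

Fix a cutoff $\chi_0$ equal to $1$ on $\{r'\le r\le R_0+2\}$, where $r'>r_0$ and
$dr$ is timelike for $r\le r'$. Put
\[
U_k=(\chi_0|\phi|_k^2)^+ .
\]

\begin{proposition}\label{loc}
For every $\chi$ and $k\ge1$ we have $(\chi|\phi|_k^2)^+\preceq CU_k$. If $\chi$ is
supported in $r>R_0+1$, then
\begin{equation}\label{shell}
(\chi|\phi|_k^2)^+\preceq C\,1_{\{R_0\le r\le R_0+1\}}\sum_{i<k}|T^i\phi|_1^2 .
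\end{equation}
\end{proposition}
\begin{proof}
Where $T$ is timelike, $g^{ij}\pa_i\pa_j$ is elliptic. Bochner's identity and
induction on the number of spatial derivatives bound $\chi|\phi|_k^2$ by
$C\chi'\sum_{i<k}|T^i\phi|_1^2$ plus a spatial divergence. The currents
$J^\infty[T^i\phi]$ then give~\eqref{shell}.

Near $r_0$ use $\theta(r)e^{Ar}\sum_{|\alpha|<k}(J^N[\pa^\alpha\phi]
+|\pa^\alpha\phi|^2N)$, where $\theta$ is nondecreasing and vanishes near $r_0$.
For large $A$ its divergence is at most $-\theta|\phi|_k^2$ for $r\le r'$. Cut it
off just beyond $r'$.
\end{proof}

\begin{proposition}\label{parts}
{\rm(a)} A sum of terms $c\,\pa^\alpha\phi\,\pa^\beta\phi$ with $|\alpha|=k$,
$|\beta|=k-1$, $c\in C^1$ equals $\dv Y+Q'$, with $Y$ and $Q'$ of order $k-1$. For
$G(x,\pa)\phi\cdot G'(x,\pa)\phi$, the symbol of $Q'$ is $\pm\frac12\{G,G'\}$ at the
common zeros of $G$ and $G'$, with a universal sign.

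{\rm(b)} If $Q$ has order $k\ge2$ and $C^2$ coefficients, and its symbol vanishes
on the null cone, then for all $\epsilon>0$
\[
\pm\chi Q\preceq\epsilon\,\pa_t(\chi|\phi|_k^2)+C_\epsilon U_{k-1}.
\]
\end{proposition}
\begin{proof}
(a) Moving one derivative at a time, an odd number of integrations by parts
exchanges $\alpha$ and $\beta$. The symbol of $Q'$ is the second term in the
expansion of $\frac12(G^*G'+G'^*G)$.

(b) The symbol is divisible by $p$, so by~\eqref{wave} we may assume it is zero.
The top order part is then a combination of expressions
$\pa_\mu\psi_1\pa_\nu\psi_2-\pa_\nu\psi_1\pa_\mu\psi_2$, which are divergences.
With (a), this gives $\chi Q=\dv Y+Q'$ with $Q'$ of order $k-1$ and
$|Y^0|\le E:=\epsilon\chi|\phi|_k^2+C_\epsilon\chi'|\phi|^2_{k-1}$. Use the
admissible currents $ET\pm Y$ and Proposition~\ref{loc}.
\end{proof}

\section{The trapped set and sums of squares}\label{secsos}

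We use coordinates $y=(\xi_1,\xi_2,\xi_3)/\tau$ on directions with $\tau\ne0$,
and pass freely between polynomials in $y$ and homogeneous polynomials in $\xi$.
Let $\pi$ be the projection to $X$. Our third assumption expresses normally
hyperbolic trapping through an escape function.

\begin{itemize}
\item[(C)] The future null covectors with $\tau=1$ contain a compact invariant
three dimensional $C^\kappa$ manifold $\Gamma$. At each of its points, some two
functions vanishing on $\Gamma$ have nonzero Poisson bracket. There is a positive
$C^\kappa$ function $q$ on the future null cone, homogeneous of degree one and
equal to a multiple of $q_\infty$ for large $r$, such that
\[
q=\tau(1+O(\dist^2)),\qquad Hq\le-c\,n^2\dist^2
\]
over compact subsets of $\{r\ge r_0\}$. Here $\dist$ is the distance of a null
direction from $\Gamma$.
\end{itemize}
We take $R_0$ larger than $r$ on $\pi(\Gamma)$. We also need one of the following.
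\begin{itemize}
\item[(D)] (Finite contact.) Near each of its points, in suitable linear
coordinates $(w,y_2,y_3)$ on the fibre, $\Gamma$ is given by
\[
F(x,w)=0,\qquad y_2=Y_2(x,w),\qquad y_3=Y_3(x,w).
\]
The functions are $C^\kappa$, $dF\ne0$, and $F(x,\cdot)$ vanishes to order at most
$m_0$.
\item[(D$'$)] Near $\pi(\Gamma)$ there are homogeneous polynomials $b',b''$ with
smooth coefficients such that $p,b',b''$ generate an $H$-invariant ideal, have
independent differentials on $\Gamma$, and vanish together only on multiples of
$\Gamma$.
\end{itemize}
Each step below costs a number of derivatives depending only on $m_0$. We take
$\kappa=\kappa(m_0)$ so large that all polynomials have $C^4$ coefficients at the
end. Under (D), let $\I$ be the ideal of polynomials vanishing on $\Gamma$. Under
(D$'$), let it consist of those which lie in $(p,b',b'')$ near $\pi(\Gamma)$. In
both cases $p\in\I$ and $H\I\subset\I$.

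Write $f\sqsupseteq f'$ if $f-f'$ is a sum of squares of polynomials plus a
multiple of $p$. We work over a compact set of $x$. The relation is local in
$x$, by a partition of unity $\sum\chi_i^2=1$.

\begin{proposition}\label{division}
Near each $x_0\in\pi(\Gamma)$ there is a triple $\bb$ of elements of $\I$, with
zero set $\Gamma$ and independent differentials there, with the following
property. Each $G\in\I$ equals $\mathbf u\cdot\bb$ with $\mathbf u$ continuous.
For all $\Lambda,\epsilon>0$ there are polynomials $\mathbf f,G_1,E$ such that
\[
G=\mathbf f\cdot\bb+G_1,\qquad
\epsilon^2E|\bb|^2-G_1^2\ \text{ is a sum of squares},
\]
and $|\mathbf f-\mathbf u|\le\epsilon$, $0\le E\le16$ for $|y|\le\Lambda$.
\end{proposition}
\begin{proof}
Under (D$'$) take $\bb=(p,b',b'')$ and $G_1=0$. Under (D) the fibre of $\Gamma$ over
$x_0$ is finite. A generic linear coordinate $w$ separates its points and serves
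in (D) at all of them.

We use Malgrange's theorem in finite differentiability
(\cite{la}, \cite[\S7.5]{ho}). Near each point of the fibre, $F$ is a
nonvanishing multiple of a monic polynomial in $w$ of degree at most $m_0$, and
$Y_j$ is congruent modulo this polynomial to a polynomial in $w$. All the data
are as differentiable as we wish if $\kappa$ is large. Let $W(x,w)$ be the
product of the monic polynomials. They are coprime, so the Chinese remainder
theorem gives $P_j(x,w)$, of degree less than $\deg W$, such that
\[
\bb=(W,\ y_2-P_2,\ y_3-P_3)
\]
defines $\Gamma$ with independent differentials.

Division gives $G=f_2\bb_2+f_3\bb_3+G_0(x,w)$. Since $G_0$ vanishes on the regular
hypersurface $W=0$, the quotient $u_1=G_0/W$ loses only one derivative. Take
$\Lambda'$ with $|w|\le\Lambda'$ on $|y|\le\Lambda$. Choose a polynomial $f_1$ within
$\epsilon$ of $u_1$ for $|w|\le2\Lambda'$, and put $G_1=G_0-f_1W$. For large $l$,
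$|G_1/W|\le\epsilon E_0$ on the real line, where $E_0=1+(w/\Lambda')^{2l}$, and
$\deg G_1<\deg E_0W$.

Put $A_\pm=2\epsilon E_0W\pm G_1$. The ratio $A_+/A_-$ is positive and
differentiable in $x$ and $w\in\mathbb R\cup\{\infty\}$. Write it as $e^{h+\bar h}$,
with $h$ bounded and holomorphic in the upper half plane; this costs one more
derivative. On the real line
\[
S:=A_-e^{h}=A_+e^{-\bar h}.
\]
The two expressions extend holomorphically to the two half planes with
polynomial growth. So $S$ is a polynomial in $w$, and
$|S|^2=A_+A_-=4\epsilon^2E_0^2W^2-G_1^2$. Take $E=4E_0^2$.
\end{proof}

We now choose global generators, homogeneous of one degree $D$. Under (D), use
cutoffs of the polynomials $y^\alpha-(y^\alpha\bmod\bb)$ with $|\alpha|\le D$,
where $D\ge\deg W$. They include $\bb$ and have no common zero at $\tau=0$. Under
(D$'$), use cutoffs of the monomial multiples of $p,b',b''$. Away from
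$\pi(\Gamma)$ use cutoffs of all monomials, and for $r\ge R_0$ use $\tau^D$ alone.
This gives finitely many $b_i\in\I$ such that
\[
\beta=\sum b_i^2\ \text{ is comparable to }\ n^{2D}\dist^2
\]
on the null cone, and $\tau^{2D}|\bb|^2\sqsubseteq C\beta$ near each point of
$\pi(\Gamma)$.

The form $p+Cn^2$ is positive definite. By (B) and Finsler's lemma on pairs of
quadratic forms, so is $-Hn+\mu p+C\tau^2$ for a suitable function $\mu$. Thus
\begin{equation}\label{quad}
n^2\sqsupseteq c|\xi|^2,\qquad -Hn\sqsupseteq cn^2-C\tau^2 .
\end{equation}

\begin{proposition}\label{sos}
There is a constant $C_0$ such that, for large $\Lambda$ and $f$ homogeneous of
degree $2d$, the following hold for all large $j$.
\begin{itemize}
\item[\rm(i)] If $f>0$ on the null cone, then $n^{2j}f\sqsupseteq cn^{2j+2d}$.
\item[\rm(ii)] If $f>0$ at null directions with $|y|\le\Lambda$, then
$\tau^{2j-2d}f+(C_0n/\Lambda)^{2j}\sqsupseteq0$.
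\item[\rm(iii)] If $f\in\I^2$ and $f\ge c\tau^{2d-2D}\beta$ at null directions with
$|y|\le\Lambda$, then $\tau^{2j+2D-2d}f+(C_0n/\Lambda)^{2j}\beta\sqsupseteq0$.
\item[\rm(iv)] $n^{2j}(Hb_i)^2\sqsubseteq Cn^{2j+2}\beta$, with $C$ independent of $j$.
\end{itemize}
\end{proposition}
\begin{proof}
Put $z=|y|^2/\Lambda^2$. We first claim that if a symmetric matrix polynomial
$F(x,y)$ is positive definite for $z\le1$, then $F+z^jI$ is a sum of matrix
squares $S^{\mathsf T}S$ for large $j$. By the matrix form of Putinar's
theorem~\cite{sh}, $F(x_0,\cdot)-cI=S_0+(1-z)S_1$, where $S_0,S_1$ are such sums.
A polynomial in $z$ which is nonnegative for $z\ge0$ is a sum of squares in $y$;
in particular this holds for $1-z+z^j/j$. So for some $l$, any $\delta>0$, and $x$
near $x_0$,
\[
F\sqsupseteq\big(c-(\delta+Cz^j/j)(1+z)^l\big)I .
\]
For small $\delta$ and large $j$, adding $z^{j+l}$ makes the scalar factor
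nonnegative. This proves the claim. No multiple of $p$ was used, so the squares
have the degree needed for homogenisation.

For (ii), apply the claim to $f+Ap^2$ with $A$ large, and use~\eqref{quad}. For
(i), do the same to $f-2cn^{2d}$, with $n$ in place of $\tau$ as denominator and
$\Lambda\ge2C_0$. Away from $\pi(\Gamma)$, (iii) and (iv) follow from (i) and (ii).

Near $\pi(\Gamma)$, write $f=\bb^{\mathsf T}\mathsf A\bb$ and $p=\mathbf u\cdot\bb$
using the continuous coefficients of Proposition~\ref{division}. Consider the
nonnegative matrix
\[
\Pi=\mathbf u\mathbf u^{\mathsf T}+p^2I+|\bb|^2I-\bb\bb^{\mathsf T},
\qquad \bb^{\mathsf T}\Pi\bb=p^2(1+|\bb|^2).
\]
Its kernel is trivial unless $p=0$. At null points off $\Gamma$ it is spanned by
$\bb$. On $\Gamma$ it is the image under $d\bb$ of the tangent space to $\{p=0\}$.
In both cases the hypothesis says that $\mathsf A$ is positive on the kernel. So
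$\mathsf A+A\Pi$ is positive definite for $z\le1$ if $A$ is large.

Now substitute $\mathbf f\cdot\bb+G_1$ for each factor $G\in\I$ in $f+Ap^2$. Bound
the cross terms by
$\pm2G_1(\mathbf f'\cdot\bb)\sqsubseteq\epsilon E|\bb|^2+\epsilon(\mathbf f'\cdot\bb)^2$,
and the products of two remainders likewise. We obtain
$f\sqsupseteq\bb^{\mathsf T}F\bb$, where the matrix polynomial $F$ is within
$O(\epsilon)$ of $\mathsf A+A\Pi$ for $z\le1$. The claim gives (iii).

Finally, Proposition~\ref{division} gives
$\tau^{2l}(Hb_i)^2\sqsubseteq Cn^{2l+2}\beta$ for some $l$, and trivially
$\beta(Hb_i)^2\sqsubseteq Cn^{2D+2}\beta$. Apply (i) to
$\tau^{2l}n^{2D}+n^{2l}\beta$ to get (iv).
\end{proof}

\section{Definition of the current at high frequency}\label{sechigh}

Assume (A), (B), (C), and (D) or (D$'$). The quantity we shall control is
\[
\B_k=|\phi|_{k-1}^2+\sum_i\sum_{|\alpha|=k-D}|b_i(x,\pa)\pa^\alpha\phi|^2 .
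\]
On the null cone its symbol is comparable to $|\xi|^{2k}\dist^2$.

\begin{proposition}\label{top}
For every $\chi$ and all large $k$,
\[
\chi\B_k+\pa_t(\chi|\phi|_k^2)\preceq C_kU_{k-1}.
\]
\end{proposition}
\begin{proof}
Take $R_1\ge R_0+2$ beyond the support of $\chi$, with $q=c_\infty q_\infty$ for
$r\ge R_1$. Let $\chi_1(r)$ be $1$ for $r\le R_1$ and $0$ for $r\ge R_1+1$. Let
$\chi_2(r)$ be $1$ for $r\le R_1+1$ and $0$ for $r\ge R_1+2$. We work over
$r\le R_1+2$. Write $N=N_1+\dots+N_4$ with $N_i$ a frame of future timelike
fields, and put $n_i=-\xi(N_i)$.

\emph{Large $y$.} By~\eqref{quad} and Proposition~\ref{sos}(iv),(i), for large $j$
\begin{equation}\label{reds}
-H(\beta n^{2j+1})\sqsupseteq j\beta n^{2j}(cn^2-C\tau^2),\qquad
n^{2j}\beta\sqsupseteq n^{2j}(cn^{2D}-C\tau^{2D}).
\end{equation}
Choose $C'$ such that each bracket is at least half its first term when
$n^2\ge C'\tau^2$. Take $\Lambda_0$ large with $\Lambda_0^2\ge2C'$, and put
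$\Lambda=2C_0\Lambda_0$.

\emph{Bounded $y$.} On null directions with $|y|\le\Lambda$, Taylor's formula gives
$q/\tau=1+\sum a_{il}b_ib_l$ with $a_{il}\in C^1$. Approximate the $a_{il}$ in $C^1$
by polynomials. Homogenising gives a polynomial $\tilde q$ of some degree $2d+1$.
Put
\[
q_0=\chi_1\tilde q+(1-\chi_1)c_\infty\tau^{2d}q_\infty .
\]
Then $Hq_0\in\I^2$. Since $Hb_i=O(\beta^{1/2})$, a good enough approximation has
$-Hq_0\ge2c_0\tau^{2d+2-2D}\beta$ on these directions, for some $c_0>0$.

Also approximate $q/n$ by a polynomial $\sigma$. Then $\tilde q-n\sigma$ is $\tau$
times a small polynomial, and $\tau$ is a linear combination of the $n_i$. So,
after increasing $d$ and decreasing $c_0$, we have $\tilde q=\sum n_i\sigma_i$ with
$\sigma_i\ge2c_0\tau^{2d}$ on these directions.

\emph{The symbol.} For large $j$ put $k=j+D+1$ and
\[
\hat q=\tau^{2j+2D-2d}q_0+(n/\Lambda_0)^{2j}\beta n,\qquad
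\hat\sigma_i=\tau^{2j+2D-2d}\sigma_i+(n/\Lambda_0)^{2j}\beta .
\]
Proposition~\ref{sos}(iii),(ii) and~\eqref{reds} give
\begin{align*}
-H\hat q&\sqsupseteq\beta\Big[c_0\tau^{2j+2}-\Big(\frac n{2\Lambda_0}\Big)^{2j+2}
+j\Big(\frac n{\Lambda_0}\Big)^{2j}(cn^2-C\tau^2)\Big],\\
\hat\sigma_i&\sqsupseteq c_0\tau^{2j+2D}-\Big(\frac n{2\Lambda_0}\Big)^{2j+2D}
+\Big(\frac n{\Lambda_0}\Big)^{2j}(cn^{2D}-C\tau^{2D}).
\end{align*}
Both binary forms in $(n,\tau)$ are positive definite for large $j$. Indeed, the
last term dominates the second if $n^2\ge C'\tau^2$, and otherwise
$(n/\Lambda_0)^{2j}\le2^{-j}\tau^{2j}$. Nonnegative binary forms are sums of
squares, so
\begin{equation}\label{symbols}
-H\hat q\sqsupseteq c_k|\xi|^{2k-2D}\beta,\qquad
\hat\sigma_i\sqsupseteq c_k|\xi|^{2k-2}.
\end{equation}

\emph{The current.} Write $\hat\sigma_i=\sum_lS_{il}^2$ modulo $p$, with small
multiples of all monomials of degree $k-1$ among the $S_{il}$. Define
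\[
\hat J=\chi_1\sum_{i,l}J^{N_i}[S_{il}(x,\pa)\phi]
+(1-\chi_1)\big(c_\infty J^\infty+\Lambda_0^{-2j}J^T\big)[T^{k-1}\phi].
\]
Since $n=\tau$ and $\beta=\tau^{2D}$ for $r\ge R_0$, its symbol is $\hat q\xi^\mu$.
Moreover $\hat J^0\ge c\chi_1\sum_{|\alpha|=k}|\pa^\alpha\phi|^2$.

Let $\theta(r)$ be nondecreasing, vanishing near $r_0$, and equal to $1$ for
$r\ge r'$ and on the support of $\chi$. Then $\theta\hat J$ is admissible. As
$\hat J$ is future causal where $\theta'\neq0$, we have
$-\dv(\theta\hat J)\ge-\theta\chi_2\dv\hat J$. By~\eqref{symbols} and
Proposition~\ref{parts}(b),
\[
\theta\chi_2\B_k+\pa_t(\theta\chi_1|\phi|_k^2)\preceq
\epsilon\,\pa_t(\theta\chi_2|\phi|_k^2)+C_\epsilon U_{k-1}.
\]
By~\eqref{shell}, $\pa_t((\chi_2-\chi_1)|\phi|_k^2)\preceq C\theta\chi_2\B_k$. So
the first term on the right is absorbed for small $\epsilon$.
\end{proof}

The error $U_{k-1}$ is of lower order, but no smaller than what $\B_k$ controls.
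The uncertainty principle at $\Gamma$ gains another derivative.

\begin{proposition}\label{unit}
There is a $k_0$ such that $U_k\preceq C_kU_{k_0}$ for all $k$.
\end{proposition}
\begin{proof}
Put $G_{il}=\chi_0n^{2D}b_i$, $G'_{il}=\{b_i,b_l\}b_l$ and $\psi=N^{k-3D}\phi$. By
Proposition~\ref{parts}(a),
\[
\pm\sum G_{il}(x,\pa)\psi\cdot G_{il}'(x,\pa)\psi=\dv Y+Q',
\]
with $Y,Q'$ of order $k-1$ in $\phi$. The symbol of $Q'$ is $n^{2k-6D}f$, where $f$ is
independent of $k$. With the right sign,
$f=\frac12n^{2D}\sum\{b_i,b_l\}^2$ on $\Gamma$, and this is positive by (C).

Let $\chi=1$ on the support of $\chi_0$. Over the support of $\chi$ we have
$f+Cn^{4D-2}\beta>0$ on the null cone. For large $k$, Propositions~\ref{sos}(i)
and~\ref{parts}(b) give
\[
\chi|\phi|_{k-1}^2\preceq
C\big(Q'+\chi\B_{k-1}+\pa_t(\chi|\phi|^2_{k-1})+U_{k-2}\big).
\]
The products $G_{il}\psi\cdot G'_{il}\psi$ are bounded by
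$\epsilon\chi\B_k+C_\epsilon\chi\B_{k-1}$, and
$-\dv Y\preceq C\pa_t(\chi|\phi|^2_{k-1})$. Proposition~\ref{top}, at orders $k$ and
$k-1$, now gives $U_{k-1}\preceq C\epsilon U_{k-1}+C_\epsilon U_{k-2}$. Take
$\epsilon$ small and iterate.
\end{proof}

\section{Nonnegativity at bounded frequency}\label{seclow}

We keep the assumptions of Section~\ref{sechigh}.

\begin{proposition}\label{low}
If $g$ is real analytic and has no modes, then $U_{k_0}\preceq0$.
\end{proposition}
\begin{proof}
Suppose not, and write $U=U_{k_0}$. We shall construct a mode. In this proof
$\phi$ is complex, and forms and currents are Hermitian. The inequalities above
persist, and a Hermitian current restricts to a real one on real $\phi$.

\emph{A functional.} By Propositions~\ref{loc} and~\ref{unit}, every compactly
supported form satisfies $\pm Q\preceq C_QU$. Since $U\preceq0$ fails,
$Q\mapsto\inf\{c:Q\preceq cU\}$ is finite and sublinear, and equals $1$ at $U$. The
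Hahn--Banach theorem gives a linear functional $\LL$ with $\LL(U)=1$ and
$\LL(Q)\le0$ whenever $Q\preceq0$.

\emph{A single frequency.} On complex polynomials put
$\|f\|^2=\LL(\chi_0|f(T)\phi|^2_{k_0+1})$. By Proposition~\ref{unit}, this is
comparable to $\LL(U[f(T)\phi])$, and $\|Tf\|\le C\|f\|$. Also
\[
2\re\langle Tf,f\rangle=\LL\big(\pa_t(\chi_0|f(T)\phi|^2_{k_0+1})\big)\ge0 .
\]
So $T$ is a bounded accretive operator on a nonzero Hilbert space. It has an
approximate eigenvalue $\lambda$, and $\re\lambda\ge0$. Take unit vectors $f_i$ with
$\|(T-\lambda)f_i\|\to0$. The numbers $\LL(Q[f_i(T)\phi])$ are bounded for each $Q$.
Replace $\LL$ by their limit along an ultrafilter. It is still monotone and
positive on $U$, and it now vanishes on every $\chi|(T-\lambda)\phi|_k^2$.

\emph{A formal solution.} For differential operators $A,B$ with smooth
coefficients, $\chi\mapsto\LL(\chi A\phi\,\overline{B\phi})$ is a measure. Write it
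as $(A,B)\sqrt{|g|}\,dx$. Since $\LL$ annihilates spatial divergences,
\begin{equation}\label{leib}
\pa_i(A,B)=(\pa_iA,B)+(A,\pa_iB).
\end{equation}
All derivatives of $(A,B)$ are therefore measures, so $(A,B)$ is a smooth
function. At each $x$ the pairing is Hermitian and nonnegative, and it
annihilates $A\Box_g$ and $A(T-\lambda)$. We may thus compute as if
$(A,B)=Au\,\overline{Bu}$ with $Pu=0$, where $P=e^{-\lambda t}\Box_ge^{\lambda t}$,
provided we use only the Leibniz rule, the Cauchy--Schwarz inequality and
integration by parts. We adopt this notation, replacing $\pa_t$ by $\lambda$ in all
operators.

\emph{Analyticity.} Let $\Omega=\{r_1\le r\le r_2\}$, with $r_1$ close to $r_0$ and
$r_2$ large. Take a function $\zeta(r)$, positive inside $\Omega$ and with simple
zeros at both ends, which increases to $1$ where $dr$ is timelike and decreases
only where $T$ is timelike. By (A) and (B), $H(\zeta n)<0$ at all null covectors
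over $\Omega$ with $\tau=0$, including those over the boundary. This persists if we
replace $\zeta$ by a $C^1$-close polynomial with the same zeros, and $N$ by any
member of an analytic frame $N_1,\dots,N_4$ close to it. It then holds uniformly
for
\[
Z=Z_c=\zeta\sum c_iN_i,\qquad c\in[1,2]^4 .
\]

Put $u_k=Z^ku$, $A_k=\|u_k\|_{H^1(\Omega)}$ and $P_i=\operatorname{ad}_Z^iP$. For
$k\ge1$, $u_k$ vanishes on $\pa\Omega$ and $\|u_k\|_{L^2}\le CA_{k-1}$. By
analyticity, the coefficients of the second order operator $P_i$, and their
first derivatives, are bounded by $C^{i+1}i!$. The top order part of $P_1$ has
symbol $2H(-\xi(Z))|_{\tau=0}$. By Finsler's lemma there is a smooth $\mu$ such that
$E=P_1-\mu P$ satisfies
\[
\re\langle Eu_k,u_k\rangle\ge cA_k^2-C\|u_k\|_{L^2}^2 .
\]
The equations $Z^{k+1}Pu=0$ and $Z^kPu=0$ give
\[
(k+1)Eu_k=-PZu_k-\sum_{i\ge2}\binom{k+1}iP_iu_{k+1-i}
+(k+1)\mu\sum_{i\ge1}\binom kiP_iu_{k-i}.
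\]
Pair this with $u_k$. Since $Z$ vanishes on $\pa\Omega$, two integrations by parts
give $|\re\langle PZu_k,u_k\rangle|\le CA_k^2$. One integration by parts bounds
the pairing of $P_iu_l$ or $\mu P_iu_l$ with $u_k$ by $C^{i+1}i!A_lA_k$. For large $k$
the factor $k+1$ absorbs the first term, and
\[
A_k\le\sum_{i=1}^kC^i\frac{k!}{(k-i)!}A_{k-i}.
\]
Hence $A_k\le C^{k+1}k!$, uniformly in $c$.

Now $Z_c^ku/k!$ is a polynomial in $c$ of degree $k$, bounded in $L^2$ by $C^{k+1}$
on a cube. Its coefficients obey the same bound with a larger $C$. They are the
Taylor coefficients of the formal solution in the coordinates
$c\mapsto\exp(Z_c)(0,x)$. These coordinates are analytic, uniformly for $x$ in a
compact subset $K$ of the interior of $\Omega$. Changing coordinates gives
$\|\pa^\alpha u\|_{L^2(K)}\le C^{|\alpha|+1}|\alpha|!$. By~\eqref{leib} and
Sobolev's inequality, locally uniformly in $X$,
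\begin{equation}\label{cauchy}
(\pa^\alpha,\pa^\alpha)^{1/2}\le C^{|\alpha|+1}|\alpha|!\,.
\end{equation}

\emph{A true solution.} Let $\mathcal H_x$ be the Hilbert space obtained from
differential operators and the pairing at $x$. By~\eqref{cauchy}, the series
\[
v_x(x')=\sum_\alpha\frac{(x'-x)^\alpha}{\alpha!}[\pa_x^\alpha]\in\mathcal H_x
\]
converges near $x$. We have
$\langle\pa^\alpha v_x,\pa^\beta v_x\rangle=(\pa^\alpha,\pa^\beta)$ there, since
by~\eqref{leib} and~\eqref{cauchy} both sides are analytic with the same Taylor
series. In particular $Pv_x=0$. For $x'$ near $x$ there is consequently an isometry
$\mathcal H_{x'}\to\mathcal H_x$ taking $v_{x'}$ to $v_x$. So $v_x$ continues
analytically along every path. As $X$ is simply connected, we obtain a global
solution $v:X\to\mathcal H_x$ of $Pv=0$ with these inner products.

It is nonzero because $\LL(U)>0$. Proposition~\ref{far} bounds $\LL(\chi r^{-4}e)$
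uniformly over cutoffs $\chi\le1$ supported in $r>R_0+1$, so $v$ has finite energy.
A nonzero component of $e^{\lambda t}v$ is a mode.
\end{proof}

\section{Perturbations of Kerr}

Fix $|a|<M$, and put $\Delta=r^2-2Mr+a^2$, $\rho^2=r^2+a^2\cos^2\vartheta$. In ingoing
coordinates $(v,r,\vartheta,\varphi)$ the Kerr metric $g_K$ satisfies
\[
\rho^2p=\Delta\xi_r^2+2\xi_r\big((r^2+a^2)\xi_v+a\xi_\varphi\big)
+\xi_\vartheta^2+\Big(a\sin\vartheta\,\xi_v+\frac{\xi_\varphi}{\sin\vartheta}\Big)^2 .
\]
Take $t=v-2r-4M\log r$, and $r_0>M$ slightly less than the horizon radius $r_+$.
Direct substitution verifies (A).

Let $\mathcal G$ be the space of smooth stationary metrics $g$ such that
$\tilde g-\tilde g_K$ is $s^3$ times a tensor smooth on $0\le s\le1/r_0$. Give it the
$C^\infty$ topology of this tensor. Analytic metrics are dense in $\mathcal G$. Below,
$\mathcal U\subset\mathcal G$ is a small neighbourhood of $g_K$ in a $C^l$ norm, for
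some finite $l$.

\begin{proposition}\label{kerr}
Every $g\in\mathcal U$ satisfies {\rm(A), (B), (C)}, and $g_K$ satisfies {\rm(D$'$)}.
Moreover $q=\ell+\tau\gamma(x,y)$, where $\ell=-\xi(L)$ with $L$ future timelike,
$\gamma$ has bounded support, and all bounds are uniform in $\mathcal U$.
\end{proposition}
\begin{proof}
At future null covectors of $g_K$ with $\tau=0$ we have $\xi_r>0$ and
$\rho^2H\xi_r=-(r-M)\xi_r^2$. So (B) holds with $N$ a timelike field close to the
null field $-\pa_r$ on the ergoregion.

From now on $\xi_r$ is the Boyer--Lindquist momentum and $m=\xi_\varphi$. For
$r>r_+$,
\[
\rho^2p=\Delta\xi_r^2-\Phi+\mathcal K,\qquad
\Phi=\big((r^2+a^2)\tau-am\big)^2/\Delta ,
\]
with $\mathcal K$ conserved. The trapped set $\Gamma$ is given by $p=\xi_r=b''=0$,
where
\[
b''=4r\Delta\tau-\Delta'\big((r^2+a^2)\tau-am\big)
\]
is a factor of $\pa_r\Phi$. This gives (D$'$), and shows $\tau>0$ on the future
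half. We use the following known facts~\cite[\S\S3.2, 3.6]{dy}. On $\Gamma$ we have
$\pa_r^2\Phi>0$, so that near $\Gamma$ the equation $b''=0$ reads $r=r_\Gamma(m)$ when
$\tau=1$. The flow is $\kappa$-normally hyperbolic at $\Gamma$ for every $\kappa$.
By~\cite{hps}, $\Gamma$ therefore persists for $g\in\mathcal U$ as
$\{p=b_1=b_2=0\}$, with $b_1,b_2$ close in $C^\kappa$ to $\xi_r$ and $r-r_\Gamma(m)$,
and jointly $C^\kappa$ in any parameters. Then $\{b_1,b_2\}\ne0$, and $G=-b_1b_2$
satisfies $HG\le-c\dist^2$ near $\Gamma$, at $\tau=1$.

We construct $q$ on Kerr. Let $\Gamma_+$ be the closed set of rays tending to $\Gamma$
in the past. Fix $\delta$ such that $Hn<0$ for $|\tau|\le\delta n$, and $\tau>2\delta n$
on $\Gamma_+$. By the radial equation, rays in $\Gamma_+\setminus\Gamma$ reach $r=r_0$
or $r=\infty$ in the future. Every ray outside $\Gamma_+$, followed to the past, goes
to infinity or has $\tau/n\to0$.

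Let $\zeta$ be even, nonincreasing on $[0,\infty)$, equal to $1$ near $0$, and
positive exactly on $(-\delta,\delta)$. Then $q_e=n\zeta(\tau/n)$ has $Hq_e\le0$,
strictly for $|\tau|<\delta n$. Next, a flow box around an escaping half ray from a
point carries a bounded function $f$ with $Hf\le0$, and $Hf<0$ at that point. We
can take $f\ge0$ for a past half ray.

Adding finitely many future boxes to a cutoff of $G$ gives $f$, of degree zero,
with $f=G$ near $\Gamma$ and $Hf<0$ on $\Gamma_+\setminus\Gamma$ for $r\le R_0+2$. Take
$A>\sup|f|$. Cut off $\tau(A+f)$ in $\delta<\tau/n<2\delta$, and by a nonincreasing
function of $r$ in $R_0+1\le r\le R_0+2$. Add a small multiple of $q_\infty$. The
result $q'\ge0$ has $Hq'<0$ on $\Gamma_+\setminus\Gamma$, near $\Gamma$ off $\Gamma$,
and for $r\ge R_0+2$.

The remaining directions where $Hq'\ge0$ form a compact set disjoint from
$\Gamma_+$. Cover those with $|\tau|\ge\delta n/2$ by finitely many past boxes, and add
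large multiples of the corresponding functions $|\tau|f$. Cut off the boxes with
$\tau/n\to0$ inside $|\tau|<\delta n/4$. On the others $q_\infty/\tau\to\infty$; cut
them off by $\zeta(\epsilon q_\infty/\tau)$, which creates an error
$O(\epsilon)|Hq_\infty|$ at large $r$. Finally add a large multiple of $q_e$, and
divide by $A$. The resulting $q\ge0$ decreases strictly off $\Gamma$. It is thus
positive, if we start from a slightly smaller $r_0$. It is linear near $\tau=0$ and
for large $r$, so it has the stated form.

For $g\in\mathcal U$, keep this expression, with $q=\tau(1+G/A)$ near $\Gamma$, and
interpolate there to the perturbed $G$. The strict inequalities persist.
\end{proof}

\begin{proposition}\label{modes}
No $g\in\mathcal U$ has a mode.
\end{proposition}
\begin{proof}
On Kerr, every solution with finite energy on $\{t=0\}$ satisfies
$\int_0^\infty\int_K|\phi|^2<\infty$ for compact $K$. This
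is~\cite[Theorem 3.1 and \S3.3]{drsr}, extended to $r>r_0$ by the red-shift
estimate. So Kerr has no modes, even of class $H^1_{\rm loc}$.

Suppose that $g_i\to g_K$ in $C^l$ have modes, and drop the index. Let $J^\ell$ be a
first order current with symbol $\ell\xi^\mu$, obtained by adding cutoffs of
multiples of $J^N+|\phi|^2N$ and $J^\infty$. Let $\theta$ be as in
Proposition~\ref{top}. Then~\eqref{modeid} for $\theta J^\ell$ shows that
$\sigma=\re\lambda$ is bounded. Normalise $\int\chi_0|\phi|_1^2=1$.
Propositions~\ref{far} and~\ref{loc} bound the energy at infinity, and
$\int_K|\phi|_1^2$ for every compact $K$.

Suppose first that $\lambda$ stays bounded. Apply~\eqref{modeid} to $\theta J^\ell$,
and use Finsler's lemma as in~\eqref{quad}, together with
$2\pa^\alpha\phi\,\overline{\pa_\alpha\phi}=\Box_g|\phi|^2$. This gives
$1\le C\int_K|\phi|^2$ for a fixed $K$. Rellich's theorem then yields a mode on Kerr,
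which is impossible.

So we may assume $\lambda=\sigma-i/h$ with $h\to0^+$. Let $\Op$ be the semiclassical
Weyl quantisation on half densities, with symbols restricted to $\tau=1$. Then
\[
-h^2P=\Op(p)+ih\sigma\Op(\pa_\tau p)+O(h^2).
\]
Add $h^2$ times~\eqref{modeid} for $\theta J^\ell$ to the identity
$h^{-1}\operatorname{Im}\langle h^2Pu,\Op(\theta\gamma)u\rangle=0$. Drop the positive
contribution of large $r$ by a cutoff $\chi(r)$. We obtain
\[
\langle\Op(f)u,u\rangle\le C(h^2+h\sigma)\|u\|^2,\qquad
f=\theta\chi(-Hq+2\sigma qHt)-qH\theta\quad\text{modulo }p .
\]
Here $\|u\|$ is the semiclassical $H^1$ norm on a fixed compact set. Changing $f$
by $p$ times a real symbol of order zero costs the same error.

Add a large multiple of $p^2/\langle\xi\rangle^2$ to each of $-Hq$, $qHt$ and
$-qHr$, the last where $\theta'\ne0$. Cut off $b_1,b_2$ near $\Gamma$, and order them so
that $\{b_1,b_2\}>0$. By (C), for small $h$,
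\[
f-c\big(b_1^2+b_2^2-h\{b_1,b_2\}\big)\ge c'(h+\sigma)\chi_0\langle\xi\rangle^2 .
\]
Up to $O(h^2)$, the bracket quantises to $BB^*\ge0$ with $B=\Op(b_1+ib_2)$. By the
Fefferman--Phong inequality~\cite[Theorem 18.6.8]{ho}, a nonnegative second order
symbol quantises to an operator bounded below by $-Ch^2$. With
Proposition~\ref{loc} we get $h+\sigma\le C(h^2+h\sigma)$, a contradiction.
\end{proof}

\begin{proposition}\label{dense}
The analytic metrics satisfying {\rm(D)} with $m_0=4$ are dense in $\mathcal U$.
\end{proposition}
\begin{proof}
In each fibre, $\{p=b_1=0\}$ is a smooth curve near $\Gamma$. Let $F(x,w)$ be the
restriction of $b_2$ to it. Call a point bad if $F=\pa_wF=\dots=\pa_w^4F=0$. These are
five equations in the four variables $(x,w)$. We find finitely many perturbations
\[
g_\eta^{-1}=g^{-1}+\rho^{-2}\sum\eta_if_i\,T\otimes T
\]
such that, for $g=g_K$, the derivative of $(F,\dots,\pa_w^4F)$ in $\eta$ is onto at
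every bad point. This is an open condition. So we may take the $f_i$ analytic and
$O(s^3)$, and it holds for all $g\in\mathcal U$ and small $\eta$. The bad triples
$(\eta,x,w)$ then form a manifold of dimension $\dim\eta-1$. Hence $g_\eta$ has no bad
point for almost every small $\eta$, and the proposition follows.

On Kerr the curve is a nondegenerate conic. If $a\ne0$ and $x$ is off the axis,
$b''=0$ is a line, and the contact has order at most two. So at a bad point either
$x$ is on the axis or $a=0$. In both cases the metric is invariant under rotation
about $x$, and the fibre of $\Gamma$ is a circle of rays confined to a sphere
$r=r_*$. Use polar coordinates $(\vartheta,\varphi)$ about $x$, and label these rays by
their initial direction $\varphi_0$. In the time $\sigma$ of the Hamiltonian
$\rho^2p$, they return to $x$ with some period $\sigma_*$, rotated by some angle
$\delta$.

Take $f=(r-r_*)f_0$ near $r_*$, with $f_0=\chi(\vartheta)\cos j\varphi$ or
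$\chi(\vartheta)\sin j\varphi$, $j\in\{0,2,4\}$. Let $\varrho$ be the first variation of
$r-r_\Gamma(m)$ on $\Gamma$. On the circle, the first variation of $F$ is $-\varrho$.
Since $\pa_\varphi f=0$ at $r_*$, Hamilton's equations give along these rays
\[
\ddot\varrho=\mu^2\varrho-2\Delta f_0,\qquad \mu^2=2\Delta\,\pa_r^2\Phi>0 .
\]
As $\varrho$ is bounded,
$\varrho(\varphi_0)=(\Delta/\mu)\int e^{-\mu|\sigma|}f_0\,d\sigma$. By rotation
invariance this is the real or imaginary part of $c_je^{ij\varphi_0}$.

Let $\chi\ge0$ concentrate at small $\vartheta>0$. Since $j$ is even, the passages
before and after each return contribute with the same phase. After
normalisation, $c_j$ thus tends to the Poisson kernel
\[
\sum_{l\in\mathbb Z}e^{-\mu\sigma_*|l|}e^{ijl\delta}>0 .
\]
The functions $1,\cos2\varphi_0,\sin2\varphi_0,\cos4\varphi_0,\sin4\varphi_0$ span the
solutions of an equation of order five, so their $4$-jets are independent at every
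point. Compactness of the bad set finishes the proof.
\end{proof}

\section{The estimates}

Say that $g$ \emph{has monotone currents} if for every compact $K\subset X$ and all
large $k$ there is an admissible current $J$, of order $k+1$ and with $J^0$ of order
$k$, such that at every point
\begin{equation}\label{main}
J^0\ge1_K|\phi|_k^2,\qquad -\dv J\ge1_K\B_k .
\end{equation}

\begin{theorem}\label{criterion}
Let $g$ be real analytic and satisfy {\rm(A), (B), (C)}, and {\rm(D)} or {\rm(D$'$)}.
Then $g$ has monotone currents if and only if it has no modes.
\end{theorem}
\begin{proof}
Necessity follows from~\eqref{modeid}. Conversely, let $\chi=1$ on $K$.
Propositions~\ref{top}, \ref{unit} and~\ref{low} give
\[
\chi\B_k+\pa_t(\chi|\phi|_k^2)\preceq CU_{k-1}\preceq CU_{k_0}\preceq0 .
\]
Add $\chi|\phi|_k^2T$ to the admissible current which realises this. The current for
the last inequality does not depend on $k$. The others have order $k$, except
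for spatial components of order $k+1$ arising from~\eqref{shell}.
\end{proof}

\begin{theorem}\label{generic}
Let $|a|<M$. The Kerr metric has monotone currents, and so does every metric in an
open dense subset of $\mathcal U$.
\end{theorem}
\begin{proof}
By Propositions~\ref{kerr} and~\ref{modes}, Theorem~\ref{criterion} applies to $g_K$
and to each metric $g_0$ of Proposition~\ref{dense}. It remains to show that every
smooth metric near such a $g_0$ has monotone currents.

Otherwise there are counterexamples converging to $g_0$. A rapidly convergent
subsequence lies on a smooth curve $g_\epsilon$ through $g_0$. For small $\epsilon$,
(D) holds jointly in $\epsilon$. Sections~\ref{secsos} and~\ref{sechigh} did not use
analyticity, and apply with $\epsilon$ as one more base variable. So for each fixed
$k$ the constants of Propositions~\ref{loc} and~\ref{unit} are uniform in $\epsilon$.

Take the current which gives $U_{k_0}\preceq0$ for $g_0$. For large $r$, replace its
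terms $J^\infty$, $J^T$ by those of $g_\epsilon$. The inequalities on its density and
divergence hold for $g_\epsilon$ up to $o(1)\chi|\phi|_k^2$, for some fixed $\chi$ and $k$.
Thus, for $g_\epsilon$,
\[
U_{k_0}\preceq o(1)(\chi|\phi|_k^2)^+\preceq o(1)U_{k_0}.
\]
Hence $U_{k_0}\preceq0$ for small $\epsilon$, and the proof of
Theorem~\ref{criterion} gives monotone currents.
\end{proof}

For compactly supported data, $r\phi$ is smooth up to $s=0$, and the flux there is
nonnegative by Proposition~\ref{far}. Integrating~\eqref{main} gives

\begin{corollary}
If $g$ has monotone currents, then every solution of~\eqref{wave} with smooth
compactly supported data satisfies, for all $t_1\ge0$,
\[
\int_{\{t_1\}\times K}|\phi|_k^2+\int_{[0,t_1]\times K}\B_k\le\int_{t=0}J^0 .
\]
The right hand side involves only derivatives of order at most $k$.
\end{corollary}

\section{Comments}

Theorem~\ref{generic} is an existence theorem. Its proof gives no bound on the
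order $k$, and takes the decay theory of Kerr, hence Whiting's mode stability, as an
input. Frequency analysis is used to show that $J$ exists. It plays no part in the
inequalities~\eqref{main} or in their application.

Some algebraic hypothesis on $\Gamma$ is needed to state~\eqref{main}. If the trapped
directions over one point were Zariski dense in the sphere of null directions, no
polynomials $b_i$ could exist. We do not know whether this happens in $\mathcal U$,
and so we do not know whether ``open dense'' can be replaced by ``all''. We have
also not treated metrics which depend on time.

\end{document}
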